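\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\val}{\operatorname{val}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Local law and universality for polynomial phases]{The Optimal-Scale Local Law and Bulk Universality\\ for Matrices with Polynomial Phases}
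\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $N\times N$ random matrices
$$X_{j,k}=\frac1{\sqrt N}\exp\Big(2\pi i\sum_{q=1}^d\omega_{j,q}k^q\Big)$$
with i.i.d.\ coefficients $\omega_{j,q}$. Adhikari and Lemm proved a local Marchenko-Pastur law for $d\geq18$ on scales $N^{-\theta}$ with $\theta<1/36$, and conjectured that it holds for all $d\geq2$ and $\theta<1$. We prove the conjecture in a stronger form: for every $d\geq 2$, the error in the Stieltjes transform is $O(\log N/(N\Im z))$ on the entire upper half-plane. We then show that the local statistics of the squared singular values converge to the sine process at every bulk energy. Thus $2N$ random variables suffice to produce GUE statistics. The only arithmetic input is the divisor bound. The proof adds one row at a time and shows that the overlaps of a new row with the existing eigenvectors are asymptotically Gaussian.
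\end{abstract}

\maketitle

\section{Introduction}

Since the work of Wigner, random matrices have served as models for spectra that contain little or no randomness. The rigorous theory of universality, on the other hand, was developed for matrices with order $N^2$ independent entries \cite{EY}. It has two levels. A \emph{local law} says that the eigenvalue density is close to its limit on intervals of length $N^{-\theta}$, ideally for all $\theta<1$. \emph{Bulk universality} says that on the scale $N^{-1}$ the eigenvalues have the same statistics as in a Gaussian ensemble. It is natural to ask how much randomness each of these statements needs.

Adhikari, Lemm and Yau \cite{ALY} proved a global law for matrices generated by the skew-shift, which depend on only $O(N)$ random variables. Adhikari and Lemm \cite{AL} then introduced the ensemble \eqref{eq:X}, in which each row is the exponential of a random polynomial of degree $d$. Using Vinogradov's mean value theorem \cite{BDG}, they obtained for $d\geq18$ the bulk estimate
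\begin{equation}\label{eq:AL}
|m_N(z)-m_{\MP}(z)|\leq\frac{N^{-\theta_0}}{\Im z},\qquad \theta_0=\frac{p/18-1}{2p+4}<\frac1{36},\quad p=\Big\lfloor\frac{17d}{16}\Big\rfloor,
\end{equation}
for the Stieltjes transform, with probability tending to one. They conjectured that \eqref{eq:AL} holds with $\theta_0=1-\eps$ for every $d\geq2$ and $\eps>0$. They also predicted universal gap statistics, which they had observed numerically.

In this paper we prove the conjecture (Theorem \ref{thm:main}), with a single logarithm in place of $N^\eps$ and with no restriction on $z$. We also prove bulk universality at fixed energy for every $d\geq 2$ (Theorem \ref{thm:sine}).

Matrices with independent rows and dependence within rows have been studied intensively. Weak concentration of quadratic forms in a row suffices for the global law \cite{BZ}. For local laws, the hypothesis used so far is that an unnormalized row $\mathbf x$ satisfies
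\begin{equation}\label{eq:QFC}
\P\big(|\mathbf x^*A\mathbf x-\E\,\mathbf x^*A\mathbf x|>N^\eps\|A\|_{\mathrm{HS}}\big)\leq C_{\eps,D}N^{-D}\qquad\text{for all }A,\ \eps>0,\ D>0.
\end{equation}
Under conditions of this kind, optimal local laws were proved by Pillai and Yin \cite{PY}, Fan, Ma, Paquette and Wang \cite{FMPW}, and Ma and Misiakiewicz \cite{MM}. Edge universality was established very recently \cite{CL,MFM,MYZ}. These works do not treat bulk statistics. They also do not apply here, because \eqref{eq:QFC} fails for every fixed $d$. Indeed, for uniform coefficients and $A$ the projection onto the constant vector, $\mathbf x^*A\mathbf x$ is of order $N$ with probability at least $c_dN^{-d(d+1)/2}$. Our local law needs only the \emph{variance} of quadratic forms. We know of no earlier improvement of \eqref{eq:AL}.

\section{Model and main results}

\subsection{The model}
We write $e[t]=\exp(2\pi it)$ and $\C_+=\{\Im z>0\}$.

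\begin{defn}[The ensemble of \cite{AL}]
Let $\omega_{j,q}$, for $1\leq j\leq N$ and $1\leq q\leq d$, be independent random variables on $\R/\Z$ with a common density $\rho$. Set
\begin{equation}\label{eq:X}
[X_N]_{jk}=\frac1{\sqrt N}\,e\Big[\sum_{q=1}^d\omega_{j,q}k^q\Big],\qquad 1\leq j,k\leq N.
\end{equation}
\end{defn}

\begin{ass}\label{ass}
The Fourier coefficients of $\rho$ satisfy $\sum_{n\in\Z}|\hat\rho(n)|<\infty$.
\end{ass}

This assumption is in force throughout. It is weaker than the condition $\|\rho'\|_\infty<\infty$ of \cite{AL}, by Cauchy-Schwarz and Parseval.

Let $\sigma_1^2\leq\dots\leq\sigma_N^2$ be the eigenvalues of $X_NX_N^*$, and put
$$m_N(z)=\frac1N\sum_{j=1}^N\frac1{\sigma_j^2-z},\qquad F_N(E)=\frac1N\#\{j:\sigma_j^2\leq E\}.$$
We denote by $m_\MP$ and $F_\MP$ the Stieltjes transform and the distribution function of the Marchenko-Pastur density $\rho_\MP(t)=\frac1{2\pi t}\sqrt{t(4-t)}$ on $(0,4)$.

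Constants $c,C$ may depend on $\rho$ and on parameters that have been fixed, but never on $N$ or $d$. We always take $N$ sufficiently large.

\subsection{Main results}

\begin{thm}[Local law]\label{thm:main}
Let $d\geq2$ and fix $D>0$. With probability at least $1-N^{-D}$,
$$|m_N(z)-m_\MP(z)|\leq\frac{C\log N}{N\Im z}\qquad\text{for all }z\in\C_+.$$
\end{thm}

The sine process is the determinantal point process with kernel $\frac{\sin\pi(t-t')}{\pi(t-t')}$. It is the bulk limit of the GUE.

\begin{thm}[Bulk universality]\label{thm:sine}
Let $d\geq2$ and fix $E\in(0,4)$. As $N\to\infty$, the point process
$$\sum_{j=1}^N\delta_{N\rho_\MP(E)(\sigma_j^2-E)}$$
converges in distribution, for the vague topology, to the sine process.
\end{thm}

\begin{cor}[Gap distribution]\label{cor:gap}
Let $d\geq2$, and let $\nu_{\mathrm{GM}}$ be the Gaudin-Mehta law of a typical gap of the sine process. For every bounded continuous $f$,
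$$\E\,\frac1N\sum_{j=1}^{N-1}f\big(NF_\MP(\sigma_{j+1}^2)-NF_\MP(\sigma_j^2)\big)\longrightarrow\int f\,d\nu_{\mathrm{GM}}.$$
\end{cor}

\begin{rmk}
(i) The condition $d\geq2$ is sharp. For $d=1$ and uniform $\rho$, the limiting fourth moment of $X_NX_N^*$ is $44/3$ instead of $14$, and all limiting moments are finite \cite{RD}. Hence even the global Marchenko-Pastur law fails.

(ii) Letting $z$ approach an eigenvalue shows that the power of $N$ in Theorem \ref{thm:main} is optimal.

(iii) In all our results the degree $d$ may depend on $N$.
\end{rmk}

\subsection{Rigidity of eigenvalues}
We deduce Theorem \ref{thm:main} from the following estimate, which includes both spectral edges.

\begin{thm}[Rigidity]\label{thm:rigid}
Let $d\geq2$ and fix $D>0$. With probability at least $1-N^{-D}$,
$$\sup_{E\in\R}|F_N(E)-F_\MP(E)|\leq\frac{C\log N}N.$$
\end{thm}

\subsection{Delocalization bounds for eigenvectors}
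The next result replaces the bound $CN^{-\theta}$, $\theta<\theta_0$, of \cite{AL}.

\begin{thm}[Complete delocalization]\label{thm:deloc}
Let $d\geq2$ and fix $\kappa\in(0,1)$. With probability at least $1-2N^{-1/5}$, every unit eigenvector $u$ of $X_NX_N^*$ or $X_N^*X_N$ with eigenvalue in $[\kappa,4-\kappa]$ satisfies $\|u\|_\infty^2\leq C(\log N)^6/N$.
\end{thm}

Corollary \ref{cor:gap} and Theorem \ref{thm:deloc} are proved in the appendix.

\subsection{Proof strategy}
The proof has six steps.
\begin{enumerate}
\item Moments of a row up to order six, from quadratic Diophantine equations.
\item A martingale that adds one row at a time. This proves Theorems \ref{thm:main} and \ref{thm:rigid}.
\item Bounds on individual entries of the Green's function.
\item A local law without logarithms on scales $L/N$, for large constant $L$.
\item Gaussianity of the overlaps between a new row and the eigenvectors.
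\item Replacement of the last $K$ rows by Gaussian rows, and the limit $K\to\infty$.
\end{enumerate}

The restrictions on $d$ and $\theta_0$ in \cite{AL} come from a large deviation estimate for a single row. Step 2 needs no such estimate. A rank-one perturbation changes the trace of the resolvent by at most $1/\Im z$, whatever the row is. The martingale therefore has bounded increments, and a variance bound gives exponential tails.

Adding rank-one terms along characteristics goes back to Marchenko and Pastur \cite{MP}, and characteristics were used for local laws in \cite{HL,vSW}. The cancellation of the first-order term in Steps 2 and 3 also appears in the work of Ma, Yu and Zhou \cite{MYZ}, who adapt a resampling method of Henheik and Knowles. The rank-one identities are standard \cite{BS}.

The main new ingredient is Step 5. The rows lie on a $d$-dimensional manifold, so they have no Gaussian component, and their high moments are far from Gaussian. We consider expected products of entries $v^*Gv'$, where $v$ and $v'$ are unused rows or Gaussian vectors. These obey a linear recursion in the number of rows. Only four moments of a row enter its leading terms, and the other terms are again of the same form but smaller. By induction, the expectations do not depend on which kind of vectors is used, to every order in $(N\Im z)^{-1}$. A sum-of-squares identity then transfers this information from a mesoscopic scale to individual eigenvectors. It uses two independent copies of a row, in the spirit of \cite{DF}. For Wigner matrices, Gaussianity of eigenvector overlaps was proved by a different method in \cite{BY}.

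Step 6 follows Johansson's approach \cite{Joh}. Kernels for sums with a Wishart matrix appear in \cite{CKW}, and a discrete analog of our short-time limit is in \cite{GP}.

\subsection{Discussion}
Theorems \ref{thm:main} and \ref{thm:rigid} use the ensemble only through Lemma \ref{lm:var}. They therefore hold for all square matrices with i.i.d.\ isotropic rows satisfying the variance bound \eqref{eq:var}. For such matrices they replace \eqref{eq:QFC} by a second moment condition and $N^\eps$ by $\log N$.

For the GUE, $\log N/N$ is the true order of the quantity in Theorem \ref{thm:rigid} \cite{CFLW}. We do not prove a matching lower bound for \eqref{eq:X}. We also do not treat the local statistics at the edges, and we have not optimized the power of the logarithm in Theorem \ref{thm:deloc}.

\section{Step 1: Low moments from Diophantine equations}

Let $x_j\in\C^N$ be the adjoint of the $j$th row of $X_N$. Let $x$ denote a generic copy, with coefficients $\omega_1,\dots,\omega_d$. Put
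$$H_n=\sum_{j=1}^nx_jx_j^*,\qquad \Sigma=N\,\E\,xx^*=I+\Delta,$$
so that $H_N=X_N^*X_N$. For a matrix $A$ we write $\av A=N^{-1}\tr A$, $\Im A=(A-A^*)/2i$ and $\|A\|_{\max}=\max|A_{kl}|$. The operator norm is $\|A\|$.

\begin{lm}\label{lm:var}
We have $\sum_{k,l}|\Delta_{kl}|\leq C$ and $c\leq\Sigma\leq C$. For every matrix $A$,
\begin{equation}\label{eq:var}
\E|x^*Ax-\av A|^2\leq CN^{-2}\|A\|_{\mathrm{HS}}^2.
\end{equation}
\end{lm}

In particular, $\Delta$ has bounded trace norm.

\begin{proof}
For $k\neq l$, the pair $(k-l,k^2-l^2)$ determines $(k,l)$. Condition on $\omega_3,\dots,\omega_d$ and bound the density of $(\omega_1,\omega_2)$ by $\|\rho\|_\infty^2$. Parseval's identity then gives \eqref{eq:var}. The same injectivity gives
$$\sum_{k,l}|\Delta_{kl}|\leq\sum_{k\neq l}|\hat\rho(k-l)||\hat\rho(k^2-l^2)|\leq\Big(\sum_n|\hat\rho(n)|\Big)^2,$$
and hence $\Sigma\leq C$.

Since $\rho$ is continuous, it is bounded below on some interval $J$. We use Haraux's form of Ingham's inequality \cite{Har}, \cite[Chapter 4]{KL}: if $\nu_1<\nu_2<\cdots$ and $\nu_{k+1}-\nu_k\to\infty$, then there is $c>0$ with $\int_J|\sum b_ke[\nu_kt]|^2dt\geq c\sum|b_k|^2$ for all finite sums. Taking $\nu_k=k^2$ and $t=\omega_2$, with the other coefficients fixed, gives $\Sigma\geq c$.
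\end{proof}

The count in the next proof is classical; compare \cite{Bou}.

\begin{lm}\label{lm:wick}
Fix $\eps>0$. For all matrices $A,B$ and vectors $b$,
\begin{align}
\big|\E(x^*Ax)(x^*Bx)-\av A\av B-N^{-1}\av{AB}\big|&\leq CN^{-1+\eps}\|A\|_{\max}\|B\|_{\max},\label{eq:wick}\\
\E|x^*b|^6&\leq CN^\eps\|b\|_\infty^6.\label{eq:six}
\end{align}
\end{lm}

\begin{proof}
For $v\in\Z^2$, let $r(v)$ be the number of solutions in $\{1,\dots,N\}^4$ of
$$k+k'-l-l'=v_1,\qquad k^2+k'^2-l^2-l'^2=v_2.$$
Eliminating $l'$ gives
$$2(k-l-v_1)(k'-l-v_1)=2lv_1+v_1^2-v_2.$$
For $v=0$ this forces $\{k,k'\}=\{l,l'\}$. For $v\neq0$ the right side vanishes for at most one $l$, which contributes at most $2N$ solutions. Every other $l$ contributes at most $CN^\eps$ solutions, by the divisor bound. Thus $r(v)\leq CN^{1+\eps}$ for $v\ne0$.

Expand the expectation in \eqref{eq:wick} as a sum over $k,l,k',l'$. The terms with $v=0$ give the two main terms, up to the $N$ terms in which all four indices agree. The remaining terms are bounded in total by
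$$N^{-2}\|A\|_{\max}\|B\|_{\max}\sum_{v\neq0}|\hat\rho(v_1)||\hat\rho(v_2)|\,r(v).$$
This proves \eqref{eq:wick}. Conditioning as in Lemma \ref{lm:var}, the left side of \eqref{eq:six} is at most $CN^{-3}\|b\|_\infty^6\sum_{k,l}r(k-l,k^2-l^2)$, and the sum is $O(N^{3+\eps})$.
\end{proof}

\section{Step 2: Adding one row at a time}

\subsection{A single row}
Let $f$ be a holomorphic map from $\{\Im h>-L\}$ to $\C_+$. The inequalities of Schwarz-Pick, Harnack and Cauchy give, for $|h|\leq L/2$,
\begin{equation}\label{eq:pick}
|f'(0)|\leq\frac{\Im f(0)}L,\qquad \frac13\leq\frac{\Im f(h)}{\Im f(0)}\leq3,\qquad L|f'(h)|+L^2|f''(h)|\leq C\Im f(0).
\end{equation}
Next, let $R$ be an invertible matrix with $-\Im(R^{-1})\geq L/N$. Since $\Im R=-R\Im(R^{-1})R^*=-R^*\Im(R^{-1})R$, we have the Ward inequalities
\begin{equation}\label{eq:ward}
RR^*\leq\frac NL\Im R,\qquad R^*R\leq\frac NL\Im R,\qquad\|R\|\leq\frac NL.
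\end{equation}
Whenever a number $m\in\C_+$ has been specified, we put
$$a=\frac1{1+m},\qquad\beta=-\Im a=|a|^2\Im m.$$
Note that $\beta\leq|a|\leq1/\Im m$.

\begin{lm}[One step]\label{lm:step}
Fix $K_0\geq1$. Let $R$ be deterministic with $-\Im(R^{-1})\geq L/N$, and put $s=\av R$ and $s'=N^{-1}\av{R^2}$. Suppose that
$$L\Im m\geq2,\qquad|s-m|\leq K_0\Im m,\qquad\Im s\geq\Im m/K_0.$$
Let $y=\Sigma^{-1/2}x$ and $R^+=(R^{-1}-a/N+yy^*)^{-1}$. Then
\begin{equation}\label{eq:step}
\av{R^+}-s=\Big(a-\frac1{1+s}\Big)s'+\cE,
\end{equation}
where, with $C$ depending only on $K_0$ and $\rho$,
$$|\cE|\leq\frac CL,\qquad\E|\cE|^2\leq\frac{C\beta}{L^3},\qquad|\E\cE|\leq\frac{C\beta}{L^2}.$$
The same holds for $y=x$, with the last bound replaced by $C|a|/L^2$.
\end{lm}

\begin{proof}
Put $f(h)=\av{(R^{-1}-h/N)^{-1}}$, so that $f(0)=s$ and $f'(0)=s'$. We have $|a|\leq L/2$. For $|h|\leq|a|$, \eqref{eq:pick} gives $\Im f(h)\asymp\Im m$ and $|f(h)-m|\leq C\Im f(h)$. Hence $|1+f(h)|^{-1}\leq C|a|$. Define
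$$\hat R=(R^{-1}-a/N)^{-1},\qquad Q=y^*\hat Ry,\qquad Q'=N^{-1}y^*\hat R^2y,\qquad Z=\frac{Q'}{1+Q},$$
and put $b=(1+f(a))^{-1}$ and $Z_0=bf'(a)$. The Sherman-Morrison formula gives $\av{R^+}=f(a)-Z$. By \eqref{eq:pick}, both $f(a)-s-as'$ and $Z_0-s'/(1+s)$ are $O(\beta/L^2)$. It therefore suffices to prove the three bounds for $Z-Z_0$.

By \eqref{eq:ward} we have $|Q'|\leq2\Im Q/L$, so $|Z|\leq2/L$. Likewise $|Z_0|\leq2/L$. Lemma \ref{lm:var} and \eqref{eq:ward} give
\begin{equation}\label{eq:Qvar}
\E|Q-f(a)|^2\leq\frac{C\Im m}L,\qquad\E|Q'-f'(a)|^2\leq\frac{C\Im m}{L^3}.
\end{equation}
The exact identity
$$Z-Z_0=b(Q'-f'(a))-bZ(Q-f(a))$$
now yields $\E|Z-Z_0|^2\leq C\beta/L^3$.

If $y=\Sigma^{-1/2}x$, then $\E Q=f(a)$ and $\E Q'=f'(a)$. So $\E(Z-Z_0)=-b\,\E[(Z-Z_0)(Q-f(a))]$, which is $O(\beta/L^2)$ by Cauchy-Schwarz. If $y=x$, the trace norm bound on $\Delta$ gives $\E Q-f(a)=O(L^{-1})$ and $\E Q'-f'(a)=O(L^{-2})$. This adds $O(|a|/L^2)$.
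\end{proof}

\subsection{The martingale estimate}
Let $N/2\leq n\leq N$, $\phi=n/N$ and $z=E+i\eta\in\C_+$. Let $m=m_\phi(z)$ be the solution in $\C_+$ of the Marchenko-Pastur equation
\begin{equation}\label{eq:MP}
m^{-1}=\phi a-z.
\end{equation}
For $\phi=1$ this is $m_\MP(z)$. Taking imaginary parts in \eqref{eq:MP} shows that $\phi|am|^2\leq1$. For $0\leq k\leq n$ define
\begin{equation}\label{eq:flow}
G_k=\Big(H_k+\frac{n-k}Na\Sigma-z\Big)^{-1},\qquad s_k=\av{\Sigma G_k},\qquad L_k=(n-k)\beta+\frac{N\eta}{\|\Sigma\|}.
\end{equation}
Then $G_n=(H_n-z)^{-1}$, and
\begin{equation}\label{eq:ends}
G_0=m-\phi am\,G_0\Delta,\qquad|s_n-\av{G_n}|\leq\frac C{N\eta}.
\end{equation}
The matrices $R_k=\Sigma^{1/2}G_k\Sigma^{1/2}$ satisfy $-\Im(R_k^{-1})\geq L_k/N$. Moreover $R_{k+1}=R_k^+$ with $y=\Sigma^{-1/2}x_{k+1}$. We write $\E_k$ for expectation given $x_1,\dots,x_k$.

\begin{prop}\label{prop:avg}
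There is $C_0$, depending only on $\rho$, such that whenever $\Lambda\geq2$ and $L_n\Im m\geq\Lambda^2\log N$,
$$\P\Big(\max_{k\leq n}L_k|s_k-m|>\Lambda\log N\Big)\leq N^{C_0-\Lambda}.$$
\end{prop}

\begin{proof}
Put $u_k=L_k(s_k-m)$ and $T=\Lambda\log N$. Let $\tau$ be the first $k$ with $|u_k|>T$, and $\tau=\infty$ if there is none. Since $\Sigma G_0-m=(1-\phi am)G_0\Delta$ and $\|G_0\|\leq CN/L_0$, we have $|u_0|\leq C$.

For $k<\tau\wedge n$ we have $|s_k-m|\leq\Im m/2$. Lemma \ref{lm:step} and $L_{k+1}=L_k-\beta$ give
$$u_{k+1}=\theta_ku_k+L_{k+1}\cE_k,\qquad\theta_k=\Big(1-\frac\beta{L_k}\Big)\Big(1+\frac{as_k'}{1+s_k}\Big).$$
The first inequality in \eqref{eq:pick}, whose constant is exactly one, shows that
$$\Big|\frac{as_k'}{1+s_k}\Big|\leq\frac{|a|\Im s_k}{|1+s_k|L_k}\leq\frac\beta{L_k}\Big(1+\frac{CT}{L_k\Im m}\Big).$$
Hence $|\theta_k|\leq1+C\beta T/(L_k^2\Im m)$. Put
$$\eps_k=\frac\beta{L_k}+\frac{\beta T^2}{L_k^2\Im m}.$$
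Comparing sums with integrals and using $\beta\leq L_n$, we get
\begin{equation}\label{eq:epssum}
\sum_{k<n}\eps_k\leq\log\frac{L_0}{L_n}+\frac{T^2}{L_n\Im m}\leq3\log N.
\end{equation}

Let $\psi(u)=\exp\sqrt{1+|u|^2}$. Its first and second real derivatives are $O(\psi)$. Since $|L_{k+1}\cE_k|\leq C$, Taylor's formula and Lemma \ref{lm:step} give, for $k<\tau\wedge n$,
$$\E_k\psi(u_{k+1})\leq(1+C\beta/L_k)\,\psi(\theta_ku_k)\leq e^{C\eps_k}\psi(u_k).$$
Thus $\E\psi(u_{\tau\wedge n})\leq N^{C_0}$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:rigid} and \ref{thm:main}}
Take $n=N$, a large constant $\Lambda$, and $E\in[0,4]$. The function $\eta\mapsto\eta\Im m_\MP(E+i\eta)$ increases continuously from $0$ to $1$. So we can choose $\eta$ with $L_N\Im m=\Lambda^2\log N$. We keep the notation of the last proof.

Let $\Phi_k=\Im\tr\log G_k^{-1}$, with the principal branch. This is well defined because $G_k^{-1}$ has negative imaginary part. We pass from $G_k^{-1}$ to $G_{k+1}^{-1}$ along two line segments, first subtracting $a\Sigma/N$ and then adding $x_{k+1}x_{k+1}^*$. With $f$ and $Q$ as in Lemma \ref{lm:step} for $R=R_k$, this gives
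$$\Phi_{k+1}-\Phi_k=\arg(1+Q)-\Im\int_0^af(h)\,dh.$$
Put $\zeta=a(Q-m)$, so that $\E_k\zeta=a(f(a)-m)$. For $k<\tau\wedge N$, \eqref{eq:pick} gives
$$Y_k:=\Phi_{k+1}-\Phi_k-\Im[\log(1+m)-am]=\arg(1+\zeta)-\Im\E_k\zeta+O(\beta/L_k).$$
Moreover $|\E_k\zeta|\leq C$, and $\E_k|\zeta|^2\leq C\eps_k$ by \eqref{eq:Qvar}. The bounds $|\arg(1+\zeta)|\leq\pi|\zeta|$ and $|\arg(1+\zeta)-\Im\zeta|\leq C|\zeta|^2$ hold for all $\zeta\ne-1$. Therefore
$$|Y_k|\leq C,\qquad|\E_kY_k|+\E_kY_k^2\leq C\eps_k.$$
By \eqref{eq:epssum}, $\E\exp(\pm\sum_{k<\tau\wedge N}Y_k)\leq N^C$. So outside an event of probability $N^{C-\Lambda}$, with $C$ independent of $\Lambda$, we have $\tau=\infty$ and $|\sum_{k<N}Y_k|\leq T$.

The eigenvalues of $G_0^{-1}$ are $m^{-1}(1+am\delta_j)$, where $\delta_j$ are those of $\Delta$. Hence $\Phi_0=-N\arg m+O(1)$. We also have
$$\int\log(t-z)\rho_\MP(t)\,dt=-\log m+\log(1+m)-am,$$
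since both sides have $z$-derivative $-m$ and their difference vanishes as $z\to i\infty$. On the good event we conclude that
$$\Big|\sum_j\arg(\sigma_j^2-z)-N\int\arg(t-z)\rho_\MP(t)\,dt\Big|+N\eta|m_N(z)-m|\leq CT.$$
For real $t$ one has the elementary inequality
$$\Big|\pi\mathbf 1_{t\leq E}+\arg(t-z)+\Re\frac\eta{t-z}\Big|\leq C\Im\frac\eta{t-z}.$$
Integrating it against both spectral measures gives
$$N|F_N(E)-F_\MP(E)|\leq CT+CN\eta\Im m\leq C\Lambda^2\log N.$$
Take a union bound over the $N+1$ points $E\in[0,4]$ at which $NF_\MP(E)$ is an integer, and use monotonicity. This proves Theorem \ref{thm:rigid}. Theorem \ref{thm:main} follows, because for every $z\in\C_+$
$$|m_N(z)-m_\MP(z)|=\Big|\int\frac{F_N(t)-F_\MP(t)}{(t-z)^2}\,dt\Big|\leq\frac{\pi\|F_N-F_\MP\|_\infty}{\Im z}.$$
\qed

\section{Step 3: Entries of the Green's function}

Let $x_{N+1},x_{N+2}$ be further copies of $x$. Let $g_1,g_2$ be standard complex Gaussian vectors divided by $\sqrt N$. All these vectors are independent. Define the indexed family of \emph{test vectors at time $k$} by
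$$\cV_k=\{x_{k+1},\dots,x_{N+2},g_1,g_2\}.$$
Let $\mathcal A$ be the event that $\|v\|_\infty\leq N^{-1/8}$ and $|v^*v'-\delta_{vv'}|\leq N^{-1/8}$ for all $v,v'\in\cV_0$. By \eqref{eq:six}, a given pair of rows violates this with probability $O(N^{-9/4+\eps})$. Together with Gaussian tail bounds, this gives $\P(\mathcal A^c)\leq N^{-1/5}$.

\begin{prop}\label{prop:entry}
Fix $\kappa\in(0,1)$ and $D>0$. On $\mathcal A$, outside an event of probability $N^{-D}$, the following holds for all $N-\sqrt N\leq n\leq N$, $E\in[\kappa,4-\kappa]$, $(\log N)^6/N\leq\eta\leq1$ and $v,v'\in\cV_n$. With $z=E+i\eta$ and $G=(H_n-z)^{-1}$,
\begin{gather*}
|v^*Gv'-m_\MP(z)\delta_{vv'}|\leq C\Big(\frac{\log N}{\sqrt{N\eta}}+N^{-1/8}\Big),\\
\|G\|_{\max}+\|Gv\|_\infty+\|G^*v\|_\infty\leq C.
\end{gather*}
\end{prop}

The martingale increments are no longer bounded deterministically. However, the next row is itself a test vector, so the estimate at one time bounds the increment that actually occurs at the next time. We use this through the following inequality. If $D_j$ are real martingale differences whose conditional variances sum to at most $V$, then for $t,b>0$
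\begin{equation}\label{eq:freedman}
\P\Big(\sum_jD_j\geq t,\ \max_jD_j\leq b\Big)\leq\exp\Big(-\frac{t^2}{2V+2bt}\Big).
\end{equation}
This is Freedman's inequality \cite{Fre} for the supermartingale differences $\min(D_j,b)$.

\begin{proof}
By Lipschitz continuity and a union bound over a polynomial grid, it suffices to treat one pair $(n,z)$. We use the notation \eqref{eq:flow}. Solving \eqref{eq:MP} shows that $m=m_\MP(z)+O(N^{-1/2})$ and that $|m|,\Im m,|a|,\beta$ are all of order one. By Proposition \ref{prop:avg} with $\Lambda=\log N$, we may discard the event that $|s_j-m|>L_j^{-1/2}$ for some $j$.

Let $\mathcal T_k$ consist of $\cV_k$ and the standard basis vectors. Put $\Psi_k=L_k^{-1/2}\log N+N^{-1/8}$. This is increasing in $k$ and at most $C(\log N)^{-2}$. We claim that
\begin{equation}\label{eq:ind}
|v^*(G_k-G_0)v'|\leq\Psi_k\qquad\text{for all }k\leq n\text{ and }v,v'\in\mathcal T_k.
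\end{equation}
We have $\|G_0\|\leq C$, and $G_0$ commutes with $\Delta$. So on $\mathcal A$, \eqref{eq:ends} and Lemma \ref{lm:var} give
\begin{equation}\label{eq:init}
\|(G_0-m)v\|+\|(G_0-m)^*v\|\leq C\|\Delta v\|\leq CN^{-1/8}\qquad(v\in\cV_0).
\end{equation}
Thus \eqref{eq:ind} for $k=n$ implies the proposition.

\emph{The martingale.} Fix $k$ and $v,v'\in\mathcal T_k$. For $j<k$, let $\E_j$ denote expectation given $v,v',x_1,\dots,x_j$. The vector $x=x_{j+1}$ is independent of these. Put
$$\hat G=(G_j^{-1}-a\Sigma/N)^{-1},\qquad Q=x^*\hat Gx,\qquad U=v^*\hat Gx\,x^*\hat Gv'.$$
We have $\E_jU=N^{-1}v^*\hat G\Sigma\hat Gv'$. The resolvent identity and the Sherman-Morrison formula give
\begin{equation}\label{eq:incr}
v^*(G_{j+1}-G_j)v'=a\E_jU-\frac U{1+Q}-\frac{a^2}{N^2}v^*\hat G\Sigma G_j\Sigma\hat Gv'.
\end{equation}
Let $\chi_j$ be the indicator of the event that $|s_j-m|\leq L_j^{-1/2}$ and that $|v^*G_jv|$ and $|v'^*G_jv'|$ are at most $2\|G_0\|+1$. Define
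$$W_j=\chi_j\,\mathbf 1\big(|Q-m|\leq\tfrac12\Im m\big)\frac U{1+Q},\qquad D_j=W_j-\E_jW_j.$$

Suppose $\chi_j=1$. By \eqref{eq:ward} and the resolvent identity, each of $G_j,\hat G$ and their adjoints maps $v$ and $v'$ to vectors of norm $O(\sqrt{N/L_j})$. So the last term in \eqref{eq:incr} is $O(L_j^{-2})$. By \eqref{eq:var} and \eqref{eq:Qvar}, we have $\E_j|U|^2\leq CL_j^{-2}$ and $\E_j|Q-m|^2\leq CL_j^{-1}$. Since $|W_j-aU|\leq C|U||Q-m|$, it follows that
\begin{equation}\label{eq:W}
\E_jW_j=a\E_jU+O(L_j^{-3/2}),\qquad\E_j|W_j|^2\leq CL_j^{-2}.
\end{equation}
The second bound is trivial if $\chi_j=0$. Hence $\sum_{j<k}\E_j|D_j|^2\leq C/L_k$. For any constant $C_1$, \eqref{eq:freedman} shows that the implication
\begin{equation}\label{eq:impl}
\max_{j<k}|D_j|\leq C_1\Psi_k^2\quad\Longrightarrow\quad\Big|\sum_{j<k}D_j\Big|\leq\frac12\Psi_k
\end{equation}
fails with probability at most $4\exp(-c(\log N)^2)$. We may therefore assume it for all $k,v,v'$.

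\emph{The induction.} Suppose that \eqref{eq:ind} holds at all times $j<k$, and let $v,v'\in\mathcal T_k$. Then $\chi_j=1$ for $j<k$. The vector $x=x_{j+1}$ belongs to $\cV_j$ and differs from $v$ and $v'$. Between any two of these three vectors, the entries of $\hat G$ and $G_j$ differ by $O(L_j^{-1})$, again by \eqref{eq:ward}. So \eqref{eq:ind} and \eqref{eq:init} give
$$|v^*\hat Gx|+|x^*\hat Gv'|+|Q-m|\leq C\Psi_j.$$
Thus the indicator in $W_j$ equals one, and $|D_j|\leq C_1\Psi_k^2$ for a suitable $C_1$. Now \eqref{eq:incr}, \eqref{eq:W} and \eqref{eq:impl} yield
$$|v^*(G_k-G_0)v'|\leq\tfrac12\Psi_k+CL_k^{-1/2}\leq\Psi_k.$$
This proves \eqref{eq:ind}.
\end{proof}

\section{Step 4: The local law on large microscopic scales}

For the rest of the proof of Theorem \ref{thm:sine} we fix $E\in(0,4)$ and take $m=m_\MP(E+i0)$. Thus $\Im m=\pi\rho_\MP(E)$. In place of \eqref{eq:flow} we now use the notation
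$$G_k(w)=(H_k-E-w/N)^{-1},\qquad s_k(w)=\av{G_k(w)}.$$

\begin{prop}\label{prop:micro}
Let $N-N^{1/4}\leq n\leq N$, $|w|\leq N^{1/4}$ and $L=\Im w>0$. Then
$$\P\big(|s_n(w)-m|>L^{-2/3}\big)\leq CL^{-2/3}.$$
\end{prop}

\begin{proof}
We may assume that $L$ is large. Let $k_0=n-\lfloor\sqrt N/2\rfloor$. For $k_0\leq k\leq n$ put
$$w_k=w-(n-k)a,\qquad L_k=\Im w_k,\qquad u_k=s_k(w_k)-m,\qquad u_k'=s_k'(w_k).$$
Let $\tau$ be the first $k\geq k_0$ with $|u_k|>L_k^{-2/3}$ or $|u'_k|>L_k^{-3/2}$.

We have $L_{k_0}\asymp\sqrt N$. Apply Proposition \ref{prop:avg} and \eqref{eq:ends} with $k_0$ rows on a polynomial grid. With probability at least $1-N^{-1}$, this gives $|s_{k_0}(\zeta)-m|\leq CN^{-1/2}\log N$ for $|\zeta-w_{k_0}|\leq L_{k_0}/2$. By Cauchy's estimate,
\begin{equation}\label{eq:start}
|u_{k_0}|\leq\tfrac14L_{k_0}^{-2/3},\qquad|u'_{k_0}|\leq\tfrac14L_{k_0}^{-3/2}.
\end{equation}

Let $k<\tau\wedge n$ and $|\zeta-w_k|\leq L_k/2$. By \eqref{eq:pick}, Lemma \ref{lm:step} applies to $R=G_k(\zeta)$ and $y=x_{k+1}$, and $R^+=G_{k+1}(\zeta+a)$. The error $\cE_k(\zeta)$ in \eqref{eq:step} is holomorphic in $\zeta$. Evaluating \eqref{eq:step} and its derivative at $w_k$ gives
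\begin{align*}
u_{k+1}-u_k&=\cE_k(w_k)+O(|u_k||u_k'|),\\
u'_{k+1}-u'_k&=\cE'_k(w_k)+O(|u_k'|^2+|u_k|L_k^{-2}).
\end{align*}
Cauchy's formula gives $|\E_k\cE_k'(w_k)|\leq CL_k^{-3}$ and $\E_k|\cE_k'(w_k)|^2\leq CL_k^{-5}$. So for $k\leq\tau\wedge n$,
$$u_k=u_{k_0}+S_k+O(L_k^{-1}),\qquad u_k'=u'_{k_0}+S_k'+O(L_k^{-5/3}).$$
Here $S$ and $S'$ are martingales stopped at $\tau$, with $\E|S_k|^2\leq CL_k^{-2}$ and $\E|S'_k|^2\leq CL_k^{-4}$.

Apply Doob's inequality on each dyadic range of $L_k$. Outside an event of probability $CL^{-2/3}$, we obtain $|S_k|\leq\frac14L_k^{-2/3}$ and $|S'_k|\leq\frac14L_k^{-3/2}$ for all $k$. Together with \eqref{eq:start}, this excludes $\tau\leq n$.
\end{proof}

\section{Step 5: Gaussianity of the overlaps}

\subsection{Averaging over one row}
Put $(m_w,a_w)=(m,a)$ if $\Im w>0$, and $(m_w,a_w)=(\bar m,\bar a)$ if $\Im w<0$. For $v,v'\in\cV_k$ define
$$M^k_{vv'}(w)=v^*G_k(w)v'-m_w\delta_{vv'}.$$
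This function is holomorphic on $\C\setminus\R$. In this section, $k$ and $w$ range over
$$N-N^{1/4}\leq k\leq N,\qquad(\log N)^6\leq|\Im w|\leq|w|\leq N^{1/4}.$$
By Proposition \ref{prop:entry}, there is an event $\Omega$ with $\P(\Omega^c)\leq2N^{-1/5}$ on which
\begin{equation}\label{eq:Omega}
|M^k_{vv'}(w)|\leq\frac{C\log N}{\sqrt{|\Im w|}},\qquad\|G_k(w)\|_{\max}+\|G_k(w)v\|_\infty\leq C
\end{equation}
for all such $k,w$ and all $v,v'\in\cV_k$. We write $\E_\Omega Z=\E[\mathbf 1_\Omega Z]$.

Fix $k<N$, and abbreviate $x=x_{k+1}$ and $M=M^k$. Let $\Omega'\supset\Omega$ be the event that \eqref{eq:Omega} holds for this $k$, all $w$, and all $v,v'\in\cV_{k+1}$. It does not involve $x$. We write $Y\simeq Y'$ if
$$\E_\Omega[ZY]=\E_\Omega[ZY']+O(N^{-1/40})$$
for every random variable $Z$ that does not involve $x$ and satisfies $|Z|\leq1$ on $\Omega'$.

\begin{lm}\label{lm:average}
Let $u,v,u',v'\in\cV_{k+1}$, not necessarily distinct. With omitted arguments equal to $w$, and $\partial$ denoting the derivative in the spectral parameter,
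\begin{align}
M_{ux}M_{xv}&\simeq\partial M_{uv},\label{eq:a1}\\
M_{ux}M_{xv}M_{xx}&\simeq(\partial M_{uv})M_{xx}+\tfrac12\partial^2M_{uv},\label{eq:a2}\\
M_{ux}M_{xv}M_{u'x}(w')M_{xv'}(w')&\simeq\partial M_{uv}\,\partial M_{u'v'}(w')+T_{uv'}T_{u'v}.\label{eq:a3}
\end{align}
Here, with the quotient read as a derivative if $w=w'$,
\begin{equation}\label{eq:T}
T_{uv}=\frac1Nu^*G_k(w)G_k(w')v=\frac{M_{uv}(w)-M_{uv}(w')+(m_w-m_{w'})\delta_{uv}}{w-w'}.
\end{equation}
\end{lm}

\begin{proof}
Write $G=G_k(w)$. Then $M_{ux}M_{xv}=x^*Ax$ with $A=Gvu^*G$. Since $\|x\|=1$, also $M_{xx}=x^*Bx$ with $B=G-m_w$. On $\Omega'$ both matrices have bounded entries.

With respect to $x$, the variable $x^*Ax$ has $L^3$ norm $O(N^\eps)$ by \eqref{eq:six}, and $x^*Bx$ has bounded $L^2$ norm by \eqref{eq:var}. The quantities $\partial M,\partial^2M,T$ are bounded on $\Omega'$ by \eqref{eq:ward}. So on $\Omega'$ both sides of each relation have $L^{6/5}$ norm $O(N^\eps)$. By H\"older's inequality, we may replace $\Omega$ by $\Omega'$ at a cost $O(N^{\eps}\P(\Omega^c)^{1/6})=O(N^{-1/40})$.

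Now integrate over $x$. Lemma \ref{lm:var} gives $\E\,x^*Ax=\av A+O(N^{-1})$, and likewise for $B$. Products of two forms are given by \eqref{eq:wick}. It remains to note that
$$\av A=\partial M_{uv},\qquad N^{-1}\av{AB}=\tfrac12\partial^2M_{uv}+O(N^{-1}),\qquad N^{-1}\av{AA'}=T_{uv'}T_{u'v},$$
where $A'=G_k(w')v'u'^*G_k(w')$.
\end{proof}

\subsection{Independence of the test vectors}
A \emph{diagram} $\Gamma$ is a finite directed multigraph, with loops allowed, in which each edge $\gamma$ carries a spectral parameter $w_\gamma$. A \emph{labelling at time $k$} is an injective map $\pi$ from the vertices to $\cV_k$. Put
$$\val_k(\Gamma,\pi)=\E_\Omega\prod_{\gamma=(i,j)}M^k_{\pi(i)\pi(j)}(w_\gamma).$$
Let $\ell=\exp\sqrt{\log N}$. This scale exceeds every power of $\log N$ and is smaller than every positive power of $N$.

\begin{prop}\label{prop:iso}
Fix integers $p,\nu\geq0$ and a number $B\geq1$. There is $C$ such that the following holds. Let $\Gamma$ have $p$ edges, and suppose that
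$$0\leq N-k\leq\ell^B,\qquad\ell^{1/B}\leq L\leq|\Im w_\gamma|\leq|w_\gamma|\leq\ell^B\quad\text{for all }\gamma.$$
Then any two labellings $\pi,\pi'$ at time $k$ satisfy
$$|\val_k(\Gamma,\pi)-\val_k(\Gamma,\pi')|\leq(\log N)^CL^{-(p+\nu)/2}.$$
\end{prop}

\begin{proof}
Denote the difference by $D_k(\Gamma)$, and write $\lesssim$ for inequality up to a fixed power of $\log N$. The case $\nu=0$ follows from \eqref{eq:Omega}, and for $p=0$ the difference vanishes. We use induction on $\nu$, with an inner induction on $p$. Thus we assume the statement, for all $B$,
\begin{itemize}
\item for $\nu$ and any number of edges, and
\item for $\nu+1$ and fewer than $p$ edges.
\end{itemize}
We prove it for $\nu+1$ and $p\geq1$ edges.

Let $\Gamma_j$ be $\Gamma$ with each parameter $w$ replaced by $w-ja_w$. Its parameters have distance at least $L+j\beta$ from $\R$. The main claim is that for any two labellings at time $k+1$,
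\begin{equation}\label{eq:onestep}
|D_{k+1}(\Gamma)-D_k(\Gamma_1)|\lesssim L^{-(p+\nu+3)/2}.
\end{equation}

\emph{Bookkeeping.} We extend both labellings by sending one new vertex to $x=x_{k+1}$. This gives labellings at time $k$. Say that a term has \emph{type $(p',r)$} if it is an integral of values at time $k$ of diagrams with $p'$ edges, against a deterministic complex measure of total variation $O(L^{-r})$. We require that this measure be the same for both labellings, and that all parameters satisfy $L/2\leq|\Im w|\leq|w|\leq2\ell^B$.

Call a term \emph{negligible} if its contribution to the difference between the two labellings obeys the bound in \eqref{eq:onestep}. By the two induction hypotheses, type $(p',r)$ is negligible if
\begin{equation}\label{eq:neg}
p'+2r\geq p+3,\qquad\text{or}\qquad p'<p\ \text{ and }\ p'+2r\geq p+2.
\end{equation}
Errors $O(N^{-1/40})$ are negligible as well, since $L\leq\ell^B$.

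By Cauchy's formula, $\partial^rM_{uv}(w)$ is an integral of $M_{uv}$ against a measure of variation $O(L^{-r})$. The remainder $M_{uv}(w-a_w)-M_{uv}(w)+a_w\partial M_{uv}(w)$ is such an integral with variation $O(L^{-2})$. Finally, $T_{uv}$ is such an integral with variation $O(L^{-1})$, plus a deterministic $O(L^{-1})$ multiple of $\delta_{uv}$. To see this from \eqref{eq:T}, average $\partial M_{uv}$ over $[w,w']$ if both points lie in the same half-plane, and use $|w-w'|\geq2L$ otherwise. Since labellings are injective, the factors $\delta_{uv}$ depend only on the diagram.

\emph{Proof of \eqref{eq:onestep}.} On every edge, substitute the Sherman-Morrison formula
$$M^{k+1}_{uv}=M_{uv}-\frac{a_wM_{ux}M_{xv}}{1+a_wM_{xx}}.$$
Expand each denominator in a geometric series up to the power $M_{xx}^{\nu+1}$. A term that contains a remainder has at least $p+\nu+3$ factors $M$, so it is negligible by \eqref{eq:Omega}. In every other term, some number $i$ of edges has been replaced by paths of length two through $x$, and some number $h$ of loops has been added at $x$. Such a term has type $(p+i+h,0)$. The cases are as follows.
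\begin{itemize}
\item If $i=0$, then $h=0$, and the term is the value of $\Gamma$ at time $k$.
\item If $(i,h)=(1,0)$, then by \eqref{eq:a1} one factor $M_{uv}$ is replaced by $-a_w\partial M_{uv}$.
\item If $(i,h)=(1,1)$, then \eqref{eq:a2} gives types $(p+1,1)$ and $(p,2)$.
\item If $(i,h)=(2,0)$, then \eqref{eq:a3} gives types $(p,2)$, $(p-1,2)$ and $(p-2,2)$.
\item In all remaining cases $i+h\geq3$.
\end{itemize}
The last three cases are negligible by \eqref{eq:neg}. The first two cases together form the first-order Taylor expansion of $\val_k(\Gamma_1,\cdot)$. The remainder of that expansion has type $(p,2)$, so it is negligible too. This proves \eqref{eq:onestep}.

\emph{Iteration.} Put $j_*=\lceil L^{p+\nu+1}\rceil$. For $j\leq j_*$, the time $k-j$ and the diagram $\Gamma_j$ satisfy the hypotheses with $L+j\beta$ in place of $L$ and a larger fixed $B$. We apply \eqref{eq:onestep} $j_*$ times and bound $D_{k-j_*}(\Gamma_{j_*})$ by \eqref{eq:Omega}. Since $p\geq 1$, this gives
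$$|D_k(\Gamma)|\lesssim\sum_{j<j_*}(L+j\beta)^{-(p+\nu+3)/2}+j_*^{-p/2}\lesssim L^{-(p+\nu+1)/2},$$
which closes the induction.
\end{proof}

\subsection{Individual eigenvectors}
Fix $K\geq1$ and put $n=N-K$. Let $\lambda_\alpha$ be the eigenvalues of $N(H_n-E)$, ordered by increasing absolute value. Let $u_\alpha$ be a measurable choice of orthonormal eigenvectors, and put $\xi_\alpha(v)=\sqrt N\,u_\alpha^*v$.

\begin{prop}\label{prop:gauss}
Fix $r\geq1$. Let $x$ be a row and $\vartheta$ be uniform on $\R/\Z$, independent of each other and of $H_n$. The conditional law of $e[\vartheta](\xi_1(x),\dots,\xi_r(x))$ given $H_n$ converges weakly, in probability, to the standard complex Gaussian law on $\C^r$.
\end{prop}

\begin{proof}
Put $A_\alpha=\ell^2/(\lambda_\alpha^2+\ell^2)$ and
$$J(v,v')=\ell\,v^*\Im G_n(i\ell)\,v'=\sum_\alpha A_\alpha\overline{\xi_\alpha(v)}\xi_\alpha(v'),\qquad\chi(v)=\mathbf 1\big(J(v,v)\leq\ell^2\big).$$
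On $\Omega$ we have $\chi(v)=1$ for all $v\in\cV_n$. By Cauchy-Schwarz, $\chi(v)\chi(v')|J(v,v')|\leq\ell^2$ always. So for fixed $p\geq1$ and distinct $v,v'\in\cV_n$,
$$I(v,v'):=\E\big[\chi(v)\chi(v')|J(v,v')|^{2p}\big]=\E_\Omega|J(v,v')|^{2p}+O(\ell^{4p}N^{-1/5}).$$
We have $J(v,v')=\frac\ell{2i}(M^n_{vv'}(i\ell)-M^n_{vv'}(-i\ell))$ and $\overline{J(v,v')}=J(v',v)$. Hence the last expectation is a combination, with coefficients $O(\ell^{2p})$, of diagrams with two vertices and $2p$ edges. By Proposition \ref{prop:iso} with $L=\ell$ and $\nu=2p+2$, the number $I(v,v')$ is the same for all pairs of distinct test vectors, up to $o(1)$.

For $\boldsymbol\alpha\in\{1,\dots,N\}^p$, write $A_{\boldsymbol\alpha}=\prod_iA_{\alpha_i}$ and $\xi_{\boldsymbol\alpha}=\prod_i\xi_{\alpha_i}$. Define
$$\Theta^v_{\boldsymbol\alpha\boldsymbol\alpha'}=\E\big[\chi(v)\,\xi_{\boldsymbol\alpha}(v)\overline{\xi_{\boldsymbol\alpha'}(v)}\,\big|\,H_n\big].$$
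Expanding $|J|^{2p}$ and using the independence of the test vectors gives
\begin{multline*}
\E\sum_{\boldsymbol\alpha,\boldsymbol\alpha'}A_{\boldsymbol\alpha}A_{\boldsymbol\alpha'}\big|\Theta^{x}_{\boldsymbol\alpha\boldsymbol\alpha'}-\Theta^{g_1}_{\boldsymbol\alpha\boldsymbol\alpha'}\big|^2\\
=I(x_{N+1},x_{N+2})-2I(x_{N+1},g_1)+I(g_1,g_2)=o(1).
\end{multline*}
Every summand is nonnegative. By Theorem \ref{thm:rigid} and interlacing, $A_\alpha\geq1/2$ for all $\alpha\leq r$ with probability tending to one. So $\Theta^x_{\boldsymbol\alpha\boldsymbol\alpha'}-\Theta^{g_1}_{\boldsymbol\alpha\boldsymbol\alpha'}\to0$ in probability when all indices are at most $r$.

Given $H_n$, the $\xi_\alpha(g_1)$ are independent standard complex Gaussians. Also $\E(1-\chi(v))\to0$ for every test vector. Hence the conditional moments of $e[\vartheta]\xi(x)$, weighted by $\chi(x)$, converge in probability to the Gaussian moments. (Those with unequal numbers of conjugated and unconjugated factors vanish because of $\vartheta$.) The method of moments, applied along almost surely convergent subsequences, completes the proof.
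\end{proof}

\section{Step 6: Gaussian rows and conclusion}

\subsection{Replacing the last $K$ rows}
Let $\Xi_N$ be the eigenvalue counting measure of $N(H_N-E)$. Let $\Xi_{N,K}$ be that of $N(H_{N-K}+\sum_{i=1}^Kg_ig_i^*-E)$, where the $g_i$ are independent Gaussian vectors as in Step 3.

\begin{prop}\label{prop:replace}
Fix $K$ and $0\leq f\in C_c(\R)$. Then $\E e^{-\Xi_N(f)}-\E e^{-\Xi_{N,K}(f)}\to0$ as $N\to\infty$.
\end{prop}

\begin{proof}
Let $n=N-K$. Take $v_i=e[\vartheta_i]x_{n+i}$ with independent uniform $\vartheta_i$ in the first model, and $v_i=g_i$ in the second. Define the $K\times K$ matrix
\begin{equation}\label{eq:Mmat}
\mathsf M_{ij}(w)=v_i^*G_n(w)v_j=s_n(w)\delta_{ij}+\sum_\alpha\frac{\overline{\xi_\alpha(v_i)}\xi_\alpha(v_j)-\delta_{ij}}{\lambda_\alpha-w}.
\end{equation}
The function $\det(I+\mathsf M)$ is a ratio of two characteristic polynomials of Hermitian matrices, so it has no zeros in $\C_+$. In either model, the Stieltjes transform of the counting measure is
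\begin{equation}\label{eq:splus}
s_n(w)-\partial_w\log\det(I+\mathsf M(w)).
\end{equation}

Given $H_n$, the terms with $\alpha>r$ in \eqref{eq:Mmat} have a sum whose second moment is at most $C\sum_{\alpha>r}|\lambda_\alpha-w|^{-2}$. This follows from Lemma \ref{lm:var} and its Gaussian analog. Let $L$ be a large constant. By Proposition \ref{prop:micro}, outside an event of probability $CL^{-2/3}$ we have $|s_n(iL)-m|\leq L^{-2/3}$, and therefore
$$\#\{\alpha:|\lambda_\alpha|\leq L\}\leq CL,\qquad\sum_{|\lambda_\alpha|>L}\lambda_\alpha^{-2}\leq C/L.$$
So for each $w\in\C_+$, the sum over $\alpha>r$ tends to zero in probability as $N\to\infty$ and then $r\to\infty$. The sum over $\alpha\leq r$ is a polynomial in the overlaps with bounded coefficients, and the $v_i$ are independent given $H_n$. By Proposition \ref{prop:gauss}, the finite-dimensional distributions of $(s_n,\mathsf M)$ are therefore asymptotically the same in the two models.

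The second moment bound with $r=0$ gives $\mathsf M(iL)=mI+O(L^{-1/4})$, outside an event of probability $O(L^{-1/2})$. The functions $s_n$ and $b^*\mathsf Mb$, for $b\in\C^K$, have nonnegative imaginary part. Such a function is bounded on compact subsets of $\C_+$ in terms of its value at one point. Hence $(s_n,\mathsf M)$ is tight for locally uniform convergence.

Along any subsequence on which both models converge, the limits have the same law. In the limit, $\det(I+\mathsf M)$ is almost surely not identically zero, by the estimate at $iL$. By Hurwitz's theorem it has no zeros. So the functions \eqref{eq:splus} also have the same limit law in both models. Locally uniform convergence of Stieltjes transforms implies vague convergence of the measures, and the claim follows.
\end{proof}

\subsection{Relaxation by Gaussian rows}

\begin{prop}\label{prop:relax}
Let $K\to\infty$ along a sequence. For each $K$, let $(\lambda_j)$ be a finite deterministic real sequence, and put $s(w)=\sum_j(\lambda_j-w)^{-1}$. Suppose that $s(K\zeta)\to m$ locally uniformly for $\zeta\in\C_+$. Let $\xi_1,\dots,\xi_K$ be independent standard complex Gaussian vectors. Then the eigenvalues of $\operatorname{diag}(\lambda)+\sum_{i=1}^K\xi_i\xi_i^*$ converge in distribution to the determinantal process with kernel
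$$\mathcal K_\infty(\mu,\mu')=\frac{\sin((\mu-\mu')\Im m)}{\pi(\mu-\mu')}.$$
\end{prop}

\begin{proof}
\emph{The kernel.} After an arbitrarily small perturbation, the $\lambda_j$ are distinct. Put $P(w)=\prod_j(w-\lambda_j)$ and $\gamma_K(t)=\mathbf 1_{t>0}t^{K-1}e^{-t}/(K-1)!$, and let $\mathrm V$ denote the Vandermonde determinant. The ordered new eigenvalues have density
$$\frac{\mathrm V(\mu)}{\mathrm V(\lambda)}\det[\gamma_K(\mu_i-\lambda_j)].$$
For $K=1$ this follows from the change of variables $|\xi_1(j)|^2=\prod_i(\mu_i-\lambda_j)/\prod_{i\neq j}(\lambda_i-\lambda_j)$ and Cauchy's determinant; see \cite{FR}. The general case follows from Andr\'eief's identity.

For polynomials $p$ we have $\int(1-\partial)^Kp(\mu)\,\gamma_K(\mu-\lambda)\,d\mu=p(\lambda)$. So this biorthogonal ensemble \cite{Bor} is determinantal with kernel
$$\mathcal K(\mu,\mu')=\sum_j\gamma_K(\mu'-\lambda_j)\,(1-\partial_\mu)^K\frac{P(\mu)}{(\mu-\lambda_j)P'(\lambda_j)}.$$
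It suffices to show that $e^{(\mu-\mu')\Re m}\mathcal K(\mu,\mu')\to\mathcal K_\infty(\mu,\mu')$ locally uniformly. Indeed, the Fredholm series for the Laplace functionals then converge by Hadamard's inequality. The hypothesis is stable under bounded translations, so we may take $\mu'=0$. Since $(1-\partial)^K=e^\mu(-\partial)^Ke^{-\mu}$, Cauchy's formula gives
\begin{equation}\label{eq:kernel}
e^{-\mu}\mathcal K(\mu,0)=-\frac K{2\pi i}\oint\frac{P(w)e^{-w}}{(w-\mu)^{K+1}}\sum_{\lambda_j<0}\frac{\lambda_j^{K-1}e^{\lambda_j}}{(w-\lambda_j)P'(\lambda_j)}\,dw,
\end{equation}
for any contour around $\mu$.

\emph{The contours.} Put $W(\zeta)=P(K\zeta)e^{-K\zeta}\zeta^{-K}$ and $\zeta_0=-a\in\C_+$. Then
$$\frac{W'(\zeta)}{KW(\zeta)}=-s(K\zeta)-1-\frac1\zeta\longrightarrow\frac1{\zeta_0}-\frac1\zeta.$$
So $W$ has a critical point $\zeta_K\to\zeta_0$. Locally uniformly in $\C_+$, with all derivatives,
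$$h_K(\zeta):=\frac1K\log\Big|\frac{W(\zeta)}{W(\zeta_K)}\Big|\longrightarrow h(\zeta)=\Re\frac\zeta{\zeta_0}-\log\Big|\frac\zeta{\zeta_0}\Big|-1.$$
Note that $h(e^{it}\zeta_0)=\cos t-1$ and $h(t\zeta_0)=t-\log t-1$. Also $h_K(\bar\zeta)=h_K(\zeta)$.

Let $\mathcal C$ be the circle $|u|=|\zeta_K|$. On its upper half we have
\begin{equation}\label{eq:circle}
h_K(u)\leq-c|u-\zeta_K|^2.
\end{equation}
Away from the real axis this follows from the convergence of $h_K$. Near the real axis we use that $|P|$ increases with the imaginary part, so that $h_K(u)\leq h_K(u+i\delta)+C\delta$ for small $\delta>0$.

Next fix a small $\delta$ and a large $t_0$. Consider the path that runs vertically from $0$ to $i\delta$, along $|\zeta|=\delta$ to the ray through $\zeta_K$, along this ray to $t_0\zeta_K$, and then vertically to infinity. Let $\mathcal L$ be the union of this path and its complex conjugate, oriented upward. On the arc and the ray,
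\begin{equation}\label{eq:ray}
h_K(\zeta)\geq c|\zeta-\zeta_K|^2.
\end{equation}
On a vertical line, with $t=\Im\zeta$, we have $\partial_th_K=\Im s(K\zeta)-t/|\zeta|^2$, and $t\Im s(K\zeta)$ increases in $t$. For large $K$, the latter quantity is at most $1/2$ on the first vertical piece and at least $2$ on the last. On these two pieces we therefore have, respectively,
\begin{equation}\label{eq:vert}
h_K(\zeta)\geq c+\tfrac12\log\frac\delta t,\qquad h_K(\zeta)\geq c+\log\frac t{t_0\Im\zeta_K}.
\end{equation}
We also get $\deg P\geq2K$, because $\Im w\,\Im s(w)\leq\deg P$.

\emph{The limit.} We may now close $K\mathcal L$ to the left. The sum in \eqref{eq:kernel} equals
$$\frac1{2\pi i}\int_{K\mathcal L}\frac{z^{K-1}e^z}{(w-z)P(z)}\,dz+\frac{w^{K-1}e^w}{P(w)}\mathbf 1(w\text{ is left of }K\mathcal L).$$
Put $\varphi(u)=(1-\mu/(Ku))^{-K-1}$, which converges to $e^{\mu/u}$ uniformly on $\mathcal C$. Substituting $w=Ku$ and $z=K\zeta$ gives
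$$e^{-\mu}\mathcal K(\mu,0)=-\frac1{2\pi i}\int_{\zeta_K}^{\bar\zeta_K}\frac{\varphi(u)}{u^2}\,du-\frac1{(2\pi i)^2}\oint_{\mathcal C}\int_{\mathcal L}\frac{W(u)}{W(\zeta)}\frac{\varphi(u)\,d\zeta\,du}{u\zeta(u-\zeta)},$$
where the first integral follows $\mathcal C$ counterclockwise. The two contours meet only at $\zeta_K$ and $\bar\zeta_K$, at right angles. So the double integral is $O(K^{-1/2})$ by \eqref{eq:circle}--\eqref{eq:vert}. Since $1/\zeta_0=-1-m$, the first term converges to
$$\frac{e^{\mu/\bar\zeta_0}-e^{\mu/\zeta_0}}{2\pi i\mu}=e^{-\mu(1+\Re m)}\,\frac{\sin(\mu\Im m)}{\pi\mu},$$
uniformly for bounded $\mu$. This is the required convergence.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:sine}]
Let $\Xi$ be the determinantal process with kernel $\mathcal K_\infty$, and fix $0\leq f\in C_c(\R)$. Consider any subsequence of values of $N$. By Proposition \ref{prop:replace}, we can choose from it an increasing sequence $N_K\geq K^5$ with
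$$\big|\E e^{-\Xi_{N_K}(f)}-\E e^{-\Xi_{N_K,K}(f)}\big|\leq1/K.$$
By Proposition \ref{prop:micro}, $s_{N_K-K}(K\zeta)\to m$ in probability for each $\zeta\in\C_+$. Realize all the matrices on one probability space. Along a further subsequence, the convergence holds almost surely on a countable dense set, and hence locally uniformly by Montel's theorem.

Condition on $H_{N_K-K}$ and apply Proposition \ref{prop:relax}, using the unitary invariance of the Gaussian vectors. Dominated convergence gives $\E e^{-\Xi_{N_K,K}(f)}\to\E e^{-\Xi(f)}$ along this subsequence. Since the original subsequence was arbitrary, $\E e^{-\Xi_N(f)}\to\E e^{-\Xi(f)}$. Thus $\Xi_N\to\Xi$ in distribution. Dilating by $\rho_\MP(E)=\Im m/\pi$ proves the theorem.
\end{proof}

\appendix

\section{Proof of Corollary \ref{cor:gap}}
For $E\in[\sigma_j^2,\sigma_{j+1}^2)$ let $g(E)=NF_\MP(\sigma_{j+1}^2)-NF_\MP(\sigma_j^2)$. Let $f\in C_c(0,\infty)$. The normalized sum in the corollary equals
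$$\int_0^4\frac{f(g(E))}{g(E)}\,\rho_\MP(E)\,dE,$$
where the integrand is zero outside $[\sigma_1^2,\sigma_N^2)$. By Theorem \ref{thm:sine}, $g(E)$ converges in law to the length of the gap of the sine process that contains the origin. That length has the size-biased law $t\,\nu_{\mathrm{GM}}(dt)$. Dominated convergence proves the claim for $f\in C_c(0,\infty)$. Since $\nu_{\mathrm{GM}}$ is a probability measure on $(0,\infty)$, the claim extends to bounded continuous $f$. \qed

\section{Proof of Theorem \ref{thm:deloc}}
Let $\eta=(\log N)^6/N$. If $u$ is a unit eigenvector of a Hermitian matrix $H$ with eigenvalue $E$, and $z=E+i\eta$, then $|u(k)|^2\leq\eta\Im[(H-z)^{-1}]_{kk}$. For $H=X_N^*X_N$, Proposition \ref{prop:entry} bounds these diagonal entries by $C$. For the other matrix, Schur's formula gives
$$[(X_NX_N^*-z)^{-1}]_{NN}=-\frac1{z\big(1+x_N^*(H_{N-1}-z)^{-1}x_N\big)}.$$
By Proposition \ref{prop:entry} with $n=N-1$, this is bounded for all $E\in[\kappa,4-\kappa]$ on $\mathcal A$, outside an event of probability $N^{-3}$. The event $\mathcal A$ is invariant under permutations of the rows. A union bound over the $N$ diagonal entries completes the proof. \qed

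\end{document}
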